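\documentclass[english]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\eqdef}{\stackrel{\rm def}{=}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbf D}
\newcommand{\KK}{\mathbf K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\cEnd}{\mathcal End}

\title[Derived Torelli for Kummer type]{Dual orbifolds and a derived Torelli theorem for varieties of Kummer type}
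\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We transfer the duality between subgroups and scalar quotients of wreath products to generalized Kummer varieties, and we deform it to all varieties of Kummer type. This yields a Hodge theoretic condition for two such varieties to be derived equivalent. The condition is always necessary. We prove that it is sufficient unless the dimension is congruent to $2$ modulo $8$, in which case an ambiguity of index two remains.
\end{abstract}
\maketitle

\section{Introduction}
Two smooth complex projective varieties $X$ and $Y$ are derived equivalent if their bounded derived categories of coherent sheaves $\D(X)$ and $\D(Y)$ are equivalent. By the work of Mukai and Orlov \cite{O1}, two K3 surfaces are derived equivalent precisely when their Mukai lattices are Hodge isometric. The derived Torelli problem asks for a similar criterion for hyperk\"ahler varieties of higher dimension. Taelman \cite{T} attached to an equivalence a Hodge isometry of rational Mukai spaces, and Beckmann \cite{Be} found an invariant lattice for varieties of $K3^{[n]}$ type. In the opposite direction, equivalences have been obtained by deforming hyperholomorphic bundles (see \cite{M2,KK,MSYZ}). For the other known infinite series, the varieties of Kummer type, the problem goes back to a question of Namikawa \cite{N}. Magni \cite{Mag} and Yang \cite{Y1} lifted certain equivalences of abelian surfaces to their generalized Kummer varieties, and Yang \cite{Y2} adapted Beckmann's lattice methods to this series. Recently Donovan, Wang and Zhang \cite{DWZ} proved that birational varieties of Kummer type are derived equivalent. As far as we know, no necessary and sufficient condition has appeared for this deformation class, even in dimension four.

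Our starting point is Caselli's duality \cite{C} between the groups $G(r,p,q,n)$ and $G(r,q,p,n)$. In a wreath product, imposing a condition on the sum of the colors is dual to dividing by scalars. The dual of a reflection group is usually not a reflection group, and yet it governs the invariant theory of the original one. If the cyclic group of colors is replaced by an abelian surface, the first operation produces a generalized Kummer variety and the second one an orbifold. This orbifold was noticed in the erratum to \cite{N} as an obstacle, and here it is the main tool. Its line bundles supply enough autoequivalences to bound the action of every equivalence on cohomology. Its deformations let us pass from a variety of Kummer type to another one through a common dual. The outcome is Theorem \ref{main}, which solves the derived Torelli problem for Kummer type in all dimensions not congruent to $2$ modulo $8$, and so in dimensions $4$, $6$ and $8$. In dimensions $10,18,\ldots$ we fall short of a complete answer: the isometries that we realize form a subgroup of index two in the group of those that we cannot exclude.

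We state the criterion in \S\ref{def} and we construct the duality in \S\ref{dual}. In \S\ref{even} and \S\ref{odd} we compute how line bundles on the dual orbifold act on even and odd cohomology, and in \S\ref{nec} we deduce that the criterion is necessary. In \S\ref{defo} we deform the duality along twistor lines. In \S\ref{suf} we find a common dual for two varieties satisfying the criterion.

\section{Definitions and statement of the criterion}\label{def}
We fix $n\geq 3$ and let $m\eqdef n-1$. If $A$ is a complex torus of dimension two, the generalized Kummer variety $K(A)$ is the fiber over $0$ of the summation map $A^{[n]}\to A$. It has dimension $2m$, and its K\"ahler deformations are said to be of \emph{Kummer type}. We let $H\eqdef\wedge^2\Z^4$, a sum of three hyperbolic planes, and
$$
L\eqdef H\oplus\Z\delta,\qquad \Lambda_0\eqdef \Z\alpha\oplus H\oplus\Z\beta,\qquad \Lambda\eqdef\Lambda_0\oplus\Z\delta .
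$$
Here $\delta\perp\Lambda_0$ and $(\delta,\delta)=-2n$, while $\alpha,\beta$ are isotropic, orthogonal to $H$, and $(\alpha,\beta)=-1$. We write $(r,l,t,s)$ for $u=r\alpha+l+t\delta+s\beta$, so that $q(u)\eqdef(u,u)/2=q(l)-nt^2-rs$. For $w$ isotropic and $y\perp w$ we have the Eichler transvection
$$
E(w,y):u\mapsto u-(w,u)y+(y,u)w-q(y)(w,u)w,
$$
and $E(w,y)E(w,y')=E(w,y+y')$.

An oriented basis of $H^1(A,\Z)$ identifies $H^{\rm ev}(A,\Z)$ with $\Lambda_0$ and $H^2(K(A),\Z)$ with $L$, where $2\delta$ is the class of the exceptional divisor. The marked manifolds so obtained lie in one connected component $\mathfrak M$ of the moduli space, and all our markings are taken in $\mathfrak M$. We denote by $\sigma_X\in L_\C$ the class of a symplectic form on a marked manifold $X$.

\begin{defn}
Let $W$ be the group of isometries $g$ of $\Lambda$ which act on $\Lambda^*/\Lambda\cong\Z/2n$ as multiplication by $\det g$. We say that $g\in W$ is \emph{admissible} if
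$$g\beta\in\Z\beta+\Z\delta+n\Lambda.$$
The \emph{extended period} of $X$ is $\tilde\sigma_X\eqdef E(\beta,\delta/2)\sigma_X$.
\end{defn}
Every isometry preserves $\Z\delta+2n\Lambda=2n\Lambda^*$, so the admissible ones form a group.

\begin{thm}\label{main}
Let $X$ and $Y$ be marked projective varieties of Kummer type of dimension $2n-2$.
\begin{enumerate}
\item If $\D(X)\cong\D(Y)$, then $g\tilde\sigma_X\in\C\tilde\sigma_Y$ for some admissible $g$.
\item Conversely, let $g$ be admissible with $g\tilde\sigma_X\in\C\tilde\sigma_Y$. If $n\equiv2\pmod 4$ assume also that $g\beta\equiv\beta\pmod{2\Lambda}$. Then $\D(X)\cong\D(Y)$.
\end{enumerate}
\end{thm}
For $n$ even an admissible isometry sends $\beta$ to $\beta$ or to $\beta+\delta$ modulo $2\Lambda$, so the additional assumption defines a subgroup of index two.

A superscript $+$ denotes the isometries preserving the orientation of maximal positive subspaces. The stabilizer $W^+_\beta$ of $\beta$ in $W^+$ consists of the elements $E(\beta,y)\mu$, where $y\in L$ and $\mu\in O^+(L)$ acts on $L^*/L$ by $\det\mu$. These $\mu$ are exactly the monodromy operators \cite{M1,Mo}, that is, the changes of marking preserving $\mathfrak M$. Since $\mu\delta\equiv\pm\delta\pmod{2nL}$ we have
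\begin{equation}\label{remark}
E(\beta,y)\mu\,\tilde\sigma_X=E(\beta,b)\,\mu\sigma_X\quad\textrm{ for some } b\in\delta/2+L.
\end{equation}
In particular the criterion does not depend on the markings.

\section{Subgroups, quotients and duality}\label{dual}
In this section we relate $K(A)$ to quotients of other Kummer varieties. Let $Q\subset\Z^n$ be the lattice of vectors with sum zero, so that $Q^*=\Z^n/\Z\mathbf 1$ with $\mathbf 1=(1,\ldots,1)$. For an abelian surface $A$ we let $N_A\eqdef A\otimes Q\subset A^n$. It contains the diagonal subgroup $A[n]$, which plays the role of the scalars. Let $n=n_1n_2$ with $n_1,n_2$ coprime. The lattices $Q_1\eqdef Q+n_2Q^*$ and $Q_2\eqdef Q+n_1Q^*$ are dual to each other, and $A\otimes Q_i=N_A/A[n_i]$. So the dual of $N_A/A[n_1]$ is $N_{\hat A}/\hat A[n_2]$, with the two parameters exchanged as in \cite{C}. For a class $l$ of degree two on an abelian variety $T$ we denote by $l_N$ the restriction of $\sum\pr_i^*l$ to $T\otimes Q$.

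Let $I$ be the isospectral Kummer variety, with its projections $\xi:I\to N_A$ and $\eta:I\to K(A)$. The map $\eta$ is finite and flat of degree $n!$, and the functors
$$
R\xi_*\eta^*:\D(K(A))\to\D_{S_n}(N_A),\qquad \Psi\eqdef(\eta_*L\xi^*)^{S_n}:\D_{S_n}(N_A)\to\D(K(A))
$$
are equivalences commuting with the scalars \cite{BKR,Ha,Kr}. An equivalence with a linearized kernel induces an equivalence of equivariant categories \cite{P}.

We call $c_1/\rk$ the \emph{slope} of a bundle, and we use the following facts on abelian varieties.
\begin{itemize}
\item Every rational algebraic class is the slope of a simple semihomogeneous bundle, unique up to $\mathrm{Pic}^0$. This bundle is stable, and $\ch/\rk$ is the exponential of its slope. Its pull-back by an isogeny is a direct sum of such bundles, and is simple if the degree is prime to the rank \cite{Mu}.
\item Let $f:T\times\hat T\to T'\times\hat T'$ be an isometric isomorphism whose block $\hat T\to T'$ is an isogeny of degree $\rho^2$. Then $f$ determines a slope on $T\times T'$ by a rational formula in its blocks. The simple semihomogeneous bundles of this slope have rank $\rho$ and are kernels of equivalences \cite[\S4]{O2}.
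\end{itemize}

\begin{defn}
An isometry $\gamma\in SO^+(\Lambda_0)$ is \emph{of type $(n_1,n_2)$} if $r\eqdef-(\gamma\beta,\beta)>0$ and $\gamma\beta$ belongs to both $\Z\alpha+n_1\Lambda_0$ and $\Z\beta+n_2\Lambda_0$. We extend it to an element of $W^+$ by $\gamma\delta=-\delta$.
\end{defn}
Note that $r$ is prime to $n_1$. We write $\gamma^{-1}\beta=(r,y,0,*)$ and $\gamma\beta=(r,y',0,*)$. Then $E(\beta,-y'/r)\gamma E(\beta,y/r)$ exchanges $r\alpha$ and $\beta$, and so it changes the sign of the positive vector $r\alpha-\beta$. Hence there is $\phi\in O^+(L_\Q)$, with $\phi\delta=\delta$, such that
\begin{equation}\label{phi}
\gamma\, E(\beta,y/r)x=-E(\beta,y'/r)\,\phi x\qquad\textrm{for all }x\in L_\C.
\end{equation}
We use the bilinear form to regard $\phi$ also as an element of $L_\Q\otimes L_\Q$.

\begin{thm}\label{duality}
Let $A,B$ be abelian surfaces and let $\gamma:H^{\rm ev}(A,\Z)\to H^{\rm ev}(B,\Z)$ be a Hodge isometry of type $(n_1,n_2)$. There is a simple semihomogeneous bundle $\cV$ on $N_A\times N_B$, linearized under $S_n\times B[n_1]$, such that the vector bundle
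$$
\cU\eqdef\big((\eta\times\eta)_*(\xi\times\xi)^*\cV\big)^{S_n}
$$
is the kernel of an equivalence $\D(K(A))\to\D_{B[n_1]}(K(B))$. The slope of $\cV$ is $(-y/r+\varpi+y'/r)_N$, where $\varpi\in H^1(A,\Q)\otimes H^1(B,\Q)$ and $\varpi^2/2=-\phi|_H/r$. A transposition acts with trace $\rk(\cV)/r$ on the fibers of $\cV$ over its fixed points.
\end{thm}
\begin{proof}
The group $SO^+(\Lambda_0)$ is generated by the $E(\beta,l)$ and $E(\alpha,l)$ with $l\in H$ \cite{GHS}, and these are exponentials of exterior and interior multiplications. So $\gamma$ extends to an isomorphism $H^*(A,\Z)\to H^*(B,\Z)$ which intertwines the Clifford actions of $H_1\oplus H^1$ through an isometry $f$. The half-spin representation of $\mathfrak{so}_8$ is faithful, so $f$ respects the Hodge structures and is an isometric isomorphism $A\times\hat A\to B\times\hat B$. By \cite{GLO,O2} the kernel $\cE$ attached to $f$ has rank $r$ and induces $\gamma$. By \eqref{phi} its slope is $-y/r+\varpi+y'/r$, with $\varpi$ as stated.

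Modulo any integer, the annihilators of $\beta$ and $\alpha$ for the Clifford action are $H^1$ and $H_1$. Hence $f$ maps $\hat A[n_1]$ to $B[n_1]$ and $\hat A[n_2]$ to $\hat B[n_2]$. In other words its block $\hat A\to B$ is divisible by $n_2$ and its block $\hat A\to\hat B$ by $n_1$. It follows that $f\otimes1$ is integral, and so an isometric isomorphism, for both pairs
$$
(T,T')=(A\otimes Q,\,B\otimes Q_1)\quad\textrm{and}\quad (T,T')=(A\otimes\Z\mathbf 1,\,B\otimes\tfrac1{n_1}\Z\mathbf 1).
$$
We obtain kernels $\cV_1$ on $N_A\times N_B/B[n_1]$ and $\cE_1$ on $A\times B/B[n_1]$, of ranks $r^m/n_2^2$ and $r/n_2^2$. Their pull-backs $\cV$ to $N_A\times N_B$ and $\cE'$ to $A\times B$ are simple.

Let $\mathcal R$ be the pull-back of $\cE^{\boxtimes n}$ by the addition isogeny $(A\times B)\times(N_A\times N_B)\to A^n\times B^n$. It has the same slope as $\cE'\boxtimes\cV$. After twisting $\cE_1$ and $\cV_1$ by $\mathrm{Pic}^0$ we may assume that $\cE'\boxtimes\cV$ is a summand of $\mathcal R$. Then so are its translates by the elements $(b,-b\mathbf 1)$, $b\in B[n_2]$, which lie in the kernel of the isogeny. Their first factors are pairwise non-isomorphic, because $\cE_1$ defines an equivalence and a nontrivial translation is not a tensor product by a line bundle. Comparing ranks, $\mathcal R$ is the sum of these $n_2^4$ translates.

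Therefore $\cV=\pr_*\cHom(\cE',\mathcal R)$ inherits an $S_n$-linearization. The fixed locus of a transposition is connected, as $n\geq3$, so its trace is constant and is the same on all the summands. On $\mathcal R$ this trace is $r^{n-1}$, which gives the last assertion. The linearizations of a transposition and of a scalar commute up to a constant, since $\cV$ is simple, and the constant is $1$ since the trace is nonzero. So $\cV_1$ is $S_n$-linearized. Composing the resulting equivalence $\D_{S_n}(N_A)\to\D_{S_n\times B[n_1]}(N_B)$ with $R\xi_*\eta^*$ and $\Psi$ we obtain the functor with kernel $\cU$.
\end{proof}
For $n_1=1$ these are the equivalences of Magni \cite{Mag} and Yang \cite{Y1}, and the idea of splitting off a factor $A\times B$ appears in \cite{Y1}.

\section{Even cohomology}\label{even}
We fix a variety $K(A)$ and identify its cohomology with that of its deformations by parallel transport. We use the twisted Mukai vector $v(F)\eqdef\ch(F)\sqrt{\td}\,e^{\delta/2}$, and we let $\KK\subset H^*(K(A),\Q)$ be the image under $v$ of topological K-theory, even and odd. The action $\Phi^H$ of an integral functor on cohomology is normalized accordingly. For an equivalence it preserves $\KK$ and the Mukai pairing $\langle x,x'\rangle=(-1)^{\lfloor\deg x/2\rfloor}\int xx'$.

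The Lefschetz operators and their duals generate a Lie algebra $\mathfrak g\cong\mathfrak{so}(\Lambda_\Q)$, for which multiplication by $e^y$ corresponds to $E(\beta,y)$ \cite{LL,V2}. The subalgebra generated by $H^2$ is the irreducible submodule of $\mathrm{Sym}^m\Lambda_\Q$ spanned by the powers of isotropic vectors, where $u^m=m!\,r^me^{y/r}$ if $u=r\alpha+y+s\beta$ and $r\neq0$ (see \cite[\S3]{T}). By the Fujiki relation $\int e^y=n\,q(y)^m/m!$, the class of a point is $\beta^m/n$ and
\begin{equation}\label{pair}
\langle u^m,u'^m\rangle=n!\,(-(u,u'))^m.
\end{equation}
For $w\in L$ isotropic, $w^m$ is the usual cup power. Taelman's theorem \cite[Theorem A]{T} says that $\Phi^H$ normalizes $\mathfrak g$ for every equivalence $\Phi$ between projective deformations of $K(A)$. As $\Lambda$ has odd rank, $\Phi^H$ acts on $\mathfrak g$ as conjugation by an isometry of $\Lambda_\Q$, unique up to sign.

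A subscript $p$ on a lattice denotes the tensor product with $\Z_p$.
\begin{defn}
For a prime $p$ we let $G_p$ be the group of all $g\in O(\Lambda\otimes\Q_p)$ admitting a \emph{lift}. By this we mean a parity preserving isometry $\Phi$ of $\KK_p$ which acts on $\mathfrak g\otimes\Q_p$ as conjugation by $g$.
\end{defn}
This group is compact, and by Schur's lemma a lift satisfies $\Phi(u^m)=\pm(gu)^m$. Topological line bundles show that $E(\beta,y)\in G_p$ for all $y\in L_p$. Families of tori show that $G_p$ contains the image of $SL_4(\Z)$, which is transitive on the primitive isotropic vectors of $H$. The differences of these vectors span $H$.

More elements come from the dual orbifold. Let $\cS$ denote the Fourier transform of an abelian variety. On $A$ it sends $u=(r,l,0,s)$ to $\hat u=(s,\hat l,0,r)$. The dual of $N_A$ is $\hat N=\hat A^n/\hat A=N_{\hat A}/\hat A[n]$, so $\cS\Psi^{-1}$ and $\Psi$ give
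$$
\D(K(A))\cong\D_{S_n}(\hat N)\cong\D_{\hat A[n]}(K(\hat A)).
$$
Let $\mathcal L$ be a symmetric line bundle on $\hat A$ of class $\hat\lambda$. Then $\mathcal M\eqdef\bigotimes_{i<j}(\pr_i-\pr_j)^*\mathcal L$ is an $S_n$-invariant line bundle on $\hat N$, which we linearize trivially at the origin. Its class pulls back to $n\hat\lambda_N$ on $N_{\hat A}$. Tensoring by $\mathcal M$ defines an autoequivalence $\Theta_{n\lambda}$ of $\D(K(A))$. Likewise, tensoring by the $\hat A[n]$-linearized bundle $\cO(\delta)=\det(\cO^{[n]})^{-1}$ on $K(\hat A)$ defines an autoequivalence $\Theta_\delta$.

We let $\iota\eqdef\Psi\circ\mathrm{Ind}=\eta_*L\xi^*:\D(N_A)\to\D(K(A))$.
\begin{lem}\label{procesi}
We have $\iota^H(e^{l_N})=n!\,e^l$ for all $l\in H_\Q$.
\end{lem}
\begin{proof}
Since $\xi^*l_N=\eta^*l$, it is enough to prove that $v(\eta_*\cO)=n!$. If $\mathcal L$ is ample, $\Theta_{n\lambda}$ sends a general point to the image under $\iota$ of a semihomogeneous bundle, up to shift. So a nonzero multiple of $e^lv(\eta_*\cO)$, for some $l$, is the power of an isotropic vector. Hence $v(\eta_*\cO)=n!\,e^y$ for some $y$. The covering $\eta$ has ramification index two along the exceptional divisor, so $c_1(\eta_*\cO)=-n!\,\delta/2$ and $y=0$.
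\end{proof}

\begin{prop}\label{opp}
We have $E(\alpha,x)\in G_p$ for all $x\in nH_p+\Z_p\delta$. Moreover, the square of $\Theta^H_{n\lambda}$ is a lift of $E(\alpha,2n\lambda)$.
\end{prop}
\begin{proof}
Let $\cF:\D(K(A))\to\D(K(\hat A))$ be the equivalence above followed by the forgetful functor, and let $\pi:N_{\hat A}\to\hat N$ be the quotient map. Then $\cF\iota\cong\iota\pi^*\cS$. The right adjoint of $\cF$ sends this functor to $\iota\cS^{-1}\pi_*\pi^*\cS$, and so $\langle\cF^Hc,\cF^Hc'\rangle=n^4\langle c,c'\rangle$ whenever $c'$ is in the image of $\iota^H$. The usual formula for the Fourier transform of an exponential reads $\pi^*\cS^H(e^{l_N})=n^2q(l)^m\exp(\hat l_N/q(l))$. By Lemma \ref{procesi} we deduce that $\cF^H(u^m)=n^2\hat u^m$ for every isotropic $u\in\Lambda_0$.

Let $x=n\lambda$ or $x=\delta$, and let $\theta$ be an isometry lifted by $\Theta_x^H$. On the image of $\iota$, the functor $\cF$ turns $\Theta_x$ into the tensor product by a line bundle of class $n\hat\lambda$ or $\delta$. So \eqref{pair} gives
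$$
(\theta^ku,u')^m=\pm(E(\alpha,kx)u,u')^m
$$
for all $k$ and all isotropic $u,u'\in\Lambda_0$. The isotropic cone is irreducible, hence the $\Lambda_0$-blocks of $\theta^k$ and $E(\alpha,kx)$ agree up to sign. An isometry is determined by this block up to left and right multiplication by the reflection $R$ in $\delta$.

For $x=\delta$ we find $\pm\theta=E(\alpha,\pm\delta)R^j$. If $j=1$ then $\theta^2=1$, contradicting the case $k=2$. So $E(\alpha,\delta)\in G_p$. For $x=n\lambda$ we find $\pm\theta=E(\alpha,n\lambda)R^j$, which proves the second assertion. On a product of elliptic curves we can take $\lambda$ primitive and isotropic. Conjugating by $SL_4(\Z)$ and taking quotients we obtain $E(\alpha,n(w-w'))\in G_p$ for all primitive isotropic $w,w'\in H$, and this is enough.
\end{proof}

We conclude this section with some integral classes and functionals. The use of line bundles and Lagrangian projective spaces for this purpose follows \cite{Be}. We let $\nu\eqdef\alpha+\delta/2$ and $\nu_y\eqdef E(\beta,y)\nu$.
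\begin{lem}\label{tests}
Let $w\in H$ be primitive and isotropic and let $y\in L$. The classes $\beta^m/n$, $w^m$ and $n\alpha^m$ belong to $\KK$. Moreover, there are linear forms on $H^{\rm ev}$, integral on $\KK$, whose values at $u^m$ are $n(u,\nu_y)^m$ and $(u,w-\delta/2)^m$ respectively.
\end{lem}
\begin{proof}
The classes $\beta^m/n$ and $n\alpha^m$ are those of a point and of $\eta_*\cO$. The integral $\int\sqrt{\td}\,e^y$ is a polynomial in $q(y)$ \cite{Hu}. By Lemma \ref{procesi} we have $n!\int\sqrt{\td}\,e^{l-\delta/2}=\int e^{l_N}=n^2q(l)^m$, so this polynomial is $n(q(y)+n/4)^m/m!$. It follows that the pairing of a topological line bundle of class $y$ with $u^m$ is $n(-(u,\nu_y))^m$.

For the other two claims we may assume that $A=C_1\times C_2$ and $w=[C_1]$. The projection to $C_2$ induces a Lagrangian fibration $K(A)\to\mathbb P^m$ with hyperplane class $w$. Both $\delta$ and the tangent bundle are trivial on a general fiber, whose Mukai vector is therefore $w^m$. The subschemes of $C_1\times\{0\}$ form a Lagrangian $\Pi\cong\mathbb P^m$. On $\Pi$ the bundle $\cO^{[n]}$ has the class of $\cO(-1)^{\oplus n}$, so $\delta|_\Pi=c_1(\Pi)$ and a line has class $w-\delta/2$. Since $\td(\Pi)=\sqrt{\td}|_\Pi\,e^{c_1(\Pi)/2}$, we have $\chi(F|_\Pi)=\int_\Pi v(F)$. Finally $\int_\Pi u^m=(u,w-\delta/2)^m$.
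\end{proof}

\section{Odd cohomology}\label{odd}
The exact congruence and the sign in the definition of an admissible isometry will be detected by $H^3$. Recall that $K(A)$ has $b_1=0$ and $b_3=8$. In particular the component of degree three of an element of $\KK$ is an integral class.

Let $\tau\eqdef\Psi\circ\mathrm{Ind}_{S_{n-1}}^{S_n}\circ\pr_1^*:\D(A)\to\D(K(A))$. Its kernel is the structure sheaf of the universal subscheme \cite{Kr}. For $c\in H^{\rm odd}(A,\Z)$ we let $x_c$ be the component of degree three of $\tau^H(c)$. In this section $a,a'$ denote elements of $H^3(A,\Z)=H_1(A,\Z)$ and $b,b'$ elements of $H^1(A,\Z)$. A class $l\in H$ gives an alternating form $l(a,a')$ and a contraction $l(a)\in H^1(A,\Z)$. We let $M'\eqdef\{x_a\}$, $M''\eqdef\{x_b\}$, and $\Omega_l(x,x')\eqdef(n-3)!\int xx'e^l$ for $x,x'\in H^3$.

The next lemma is essentially due to O'Grady \cite{OG}. We prove it in the form that we need.
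\begin{lem}\label{h3}
Modulo torsion we have $H^3(K(A),\Z)=M'\oplus M''$. The two summands are orthogonal for $\Omega_l$, and
$$
\Omega_l(x_a,x_{a'})=\pm q(l)^{m-2}\,l(a,a'),\qquad \Omega_l(x_b,x_{b'})=\pm n\,q(l)^{m-2}\int_Albb'.
$$
\end{lem}
\begin{proof}
Let $K_*$ be the open set of subschemes supported on at least $n-1$ points. There the exceptional divisor $j:D\to K_*$ is a $\mathbb P^1$-bundle, whose normal bundle has degree $-2$ on the fibers. Its base is open in $N'/S_{n-2}$, where $N'=\{x_1=x_2\}\subset N_A$. By Grothendieck--Riemann--Roch, $x_a$ is the pull-back of the class $\sum\pr_i^*a$ on $N_A/S_n$, while $x_b=-\frac12j_*\pr_1^*b$ on $K_*$.

On the $\mathbb P^1$-bundle over a general loop in $N'$ the classes $x_a$ vanish, and $x_b$ takes the value of $b$ on the projection of the loop to $A$, which is arbitrary. Given loops $c_1,c_2,c_3$ in $A$, consider a general translate of the $3$-torus in $N_A$ spanned by $c_1\otimes(e_1-e_2)$, $c_2\otimes(e_1-e_2)$ and $c_3\otimes(e_1-e_3)$. It avoids the diagonals, so the $x_b$ vanish on it, and $x_a$ takes the value of the $3$-form $a$ on $(c_1,c_2,c_3)$. This proves the first assertion.

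Only the term $l^{2m-3}$ of $e^l$ contributes to $\Omega_l$. The image in $N_A/S_n$ of the complement of $K_*$ has dimension at most $2m-4$, so this term can be represented with compact support in $K_*$. Orthogonality follows by integrating along the fibers of $D$.

If $Q'$ is a Euclidean lattice of rank $k$ and discriminant $d$, the integral of the exponential of the class induced by $l$ on $A\otimes Q'$ is $d^2q(l)^k$. Insertions of $1$-forms are computed by the Pfaffian expansion, where a contraction is the product of $l^{-1}$ and of the scalar product of $Q'^*$. For $Q'=Q$ we have $d=n$, and the coordinate functions have scalar products $C_{ij}=\delta_{ij}-1/n$. The terms $\sum C_{ii}C_{ij}C_{jj}$ vanish, while $\sum C_{ij}^3=(n-1)(n-2)/n$. The triple contraction of $a$ and $a'$ is $\pm l(a,a')/q(l)^2$. Hence
$$
\int x_ax_{a'}e^l=\pm\frac{n^2}{n!}\cdot\frac{(n-1)(n-2)}n\,q(l)^{m-2}\,l(a,a').
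$$
For the lattice of $N'$ we have $d=2n$, and the first coordinate has square $(n-2)/2n$. Hence
$$
\int x_bx_{b'}e^l=\pm\frac24\cdot\frac{(2n)^2}{(n-2)!}\cdot\frac{n-2}{2n}\,q(l)^{m-2}\int_Albb'.\qedhere
$$
\end{proof}

For $\lambda\in H$ we let $f_\lambda\eqdef\log E(\alpha,\lambda)\in\mathfrak g$.
\begin{lem}\label{lower}
We have $f_\lambda\tau^H(b)=0$ and $f_\lambda\tau^H(a)=\pm\frac{n-1}n\,\tau^H(\lambda(a))$.
\end{lem}
\begin{proof}
The statement is linear in $\lambda$ and invariant under $SL_4(\Z)$, which acts irreducibly on $H_\Q$. So it is enough to prove it for one nonzero algebraic $\lambda$. The Fourier transform turns $\pr_1^*$ into the push-forward along the first coordinate axis $\hat A\to\hat N$, up to shift, and $\mathcal M$ restricts to $\mathcal L^{n-1}$ on this axis. Hence $\Theta_{n\lambda}^H\tau^H=\tau^HU$, where $U$ is the action of $\cS^{-1}\circ(\mathcal L^{n-1}\otimes-)\circ\cS$. We have $Ub=b$ and $Ua=a\pm(n-1)\lambda(a)$.

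By Proposition \ref{opp} we can write $(\Theta^H_{n\lambda})^2=\exp(2nf_\lambda)\zeta$, where $\zeta$ is an isometry commuting with $\mathfrak g$. The Hodge gradings belong to $\mathfrak g_\C$ \cite[\S2]{T}. So $\zeta$ preserves the Hodge and Lefschetz decompositions and the definite Hodge--Riemann forms, and it is semisimple. Thus $\exp(2nf_\lambda)$ is the unipotent part of $(\Theta^H_{n\lambda})^2$. Since $U$ is unipotent we conclude that $\exp(2nf_\lambda)\tau^H=\tau^HU^2$.
\end{proof}

\section{Isometries induced by equivalences}\label{nec}
We can now bound the groups $G_p$.
\begin{thm}\label{bound}
Every $g\in G_p$ preserves $\Lambda_p$, acts on $\Lambda_p^*/\Lambda_p$ by $\det g$, and satisfies $g\beta\in\Z_p\beta+\Z_p\delta+n\Lambda_p$.
\end{thm}
\begin{proof}
Throughout the proof $w$ denotes a primitive isotropic vector of $H$. Let $P_1$ and $P_2$ be the $\Z_p$-spans of the $G_p$-orbits of $w$ and of $w-\delta/2$. By Lemma \ref{tests} we have $(P_1,P_2)\subseteq\Z_p$. Both modules contain $H$, and hence $\beta$ and $n\alpha$ by Proposition \ref{opp}. Moreover $\delta\in P_1$ and $\delta/2\in P_2$. If $p\nmid n$ this gives $P_1\supseteq\Lambda_p$ and $P_2\supseteq\Lambda_p^*$, so $\Lambda_p=P_1$ is invariant. The other two assertions are trivial in this case.

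From now on $p\mid n$. Since $v_p(n)<m$, Lemma \ref{tests} shows that for all $g\in G_p$
\begin{equation}\label{est}
(g\beta,P_2)\subseteq p\Z_p,\qquad (g\beta,\nu)\in\Z_p,\qquad(gw,\nu)\in\Z_p,\qquad n^2(g\alpha,\nu)^m\in\Z_p.
\end{equation}
So if $u=g\beta=(r,l,t,s)$, then $r$, $l$ and $nt$ are divisible by $p$ and $s\in\Z_p$. We call $g$ \emph{regular} if $s$ is a unit. The theorem follows from the next two lemmas.
\end{proof}

\begin{lem}\label{reg}
The conclusions of Theorem \ref{bound} hold if $g$ is regular.
\end{lem}
\begin{proof}
The vectors $\nu_y$ span $\Lambda_1\eqdef\Z_p\nu+L_p+\Z_p\beta$. Let $C\eqdef\Lambda_1^*\cap\beta^\perp$. It consists of the vectors $y+k\beta$ with $y\in L_p^*$ and $k\in(y,\delta/2)+\Z_p$. Every integral class of degree $4m-2$ is the leading term of an element of $\KK$, and so is the point class. Such an element has the form $\beta^{m-1}c/n$, and pairing it with line bundles shows that $c\in C$. Hence $\beta^{m-1}c/n\in\KK_p$ for all $c\in C$. Applying a lift of $g$ and Lemma \ref{tests} we get $(u,\nu_y)^{m-1}(gc,\nu_y)\in\Z_p$. Here $(u,\nu_y)\equiv-s\pmod p$ is a unit, so
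\begin{equation}\label{curve}
gC\subseteq\Lambda_1^*.
\end{equation}
In other words, if $gc=(r',l',t',s')$ then $r'$, $l'$, $2nt'$ and $s'+nt'$ are integral.

Take $c=\delta/2n+\beta/2$. From $q(gc)=-1/4n$ we see that $2nt'$ is a unit, and then $(gc,u)=0$ gives $t\in\Z_p$. Replacing $g$ by $E(\alpha,-t\delta/s)g$ we may assume that $t=0$. Then
$$
g=E(\alpha,\lambda)\,h,\qquad\textrm{where }\lambda=l/s\in pH_p\textrm{ and }h\beta=s\beta .
$$
Let $\mu$ be the isometry of $\beta^\perp/\beta=L\otimes\Q_p$ induced by $h$. For any $c\in C$ the class of $hc$ is $l'+t'\delta-s'\lambda$, which is in $L_p^*$ because $2s'\in\Z_p$. So $\mu\in O(L_p)$.

We may also assume that $\mu\delta=\pm\delta$. Indeed $G_p$ contains $E(w,\beta)=E(\beta,-w)$, $E(w,n\alpha)=E(\alpha,-nw)$, and the conjugate $E(w,\beta+\delta-n\alpha)$ of the former by $E(\alpha,\delta)$. So it contains $E(kw,\delta)$ for all $k\in\Z_p$. Write $\mu^{-1}\delta=2nl_0+t_0\delta$, where $l_0\in H_p$ and $t_0$ is a unit. The transvection $E(kw,\delta)$ replaces $l_0$ by $l_0-t_0kw+nk^2(w,l_0)w$ and does not change $t_0$ modulo $p$. By successive approximation, a limit of products of these transvections makes $l_0=0$. We multiply $g$ on the right by its inverse.

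Let $\Phi$ be a lift of $g$. The isometry $\Phi^{-1}\exp(f_\lambda)$ acts on $\mathfrak g$ as $h^{-1}$. So it conjugates the multiplication by $k\in H_p$ into the multiplication by $k'=s^{-1}\mu^{-1}k\in H_p$. The common radical of the forms $\langle x,k^{2m-3}x'\rangle$ on odd cohomology is the sum of the components of degree at least five. Hence this isometry induces an automorphism $\psi$ of $H^3(K(A),\Q_p)$ with
\begin{equation}\label{forms}
\Omega_{k'}(\psi x,\psi x')=\Omega_k(x,x').
\end{equation}
Since $q(k')=s^{-2}q(k)$, the determinant of $\psi$ is a unit. By Lemma \ref{h3} the operators $\Omega_{k_1}^{-1}\Omega_{k_2}$ are, up to scalars, the Clifford products $k_1k_2$ acting on the two half-spin modules of $H$. They generate $\mathrm{End}(M'\otimes\Q_p)\times\mathrm{End}(M''\otimes\Q_p)$. As $\psi$ normalizes this algebra, it preserves or exchanges the two summands.

Now $\Phi^{-1}\tau^H(c)\in\KK_p$ for every integral odd class $c$ on $A$. So $\psi$ sends the component of degree three of $\exp(-f_\lambda)\tau^H(c)$ to an integral class. By Lemma \ref{lower} the classes
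$$
\psi(x_b)\qquad\textrm{and}\qquad\psi(x_a)\mp\tfrac{n-1}n\,\psi(x_{\lambda(a)})
$$
are integral. The last two terms lie in different summands, so each of them is integral. Therefore $\psi$ is an automorphism of $M'_p\oplus M_p''$, and $\lambda\in nH_p$. If $q(k)$ is a unit, then $\Omega_k$ is unimodular on $M_p'$ while $\Omega_{k'}$ is divisible by $p$ on $M_p''$. So $\psi$ does not exchange the summands. By \eqref{forms}, $\mu|_H$ is then a scalar multiple of the exterior square of an automorphism of $\Q_p^4$. An isometry of this form has determinant $1$.

By Proposition \ref{opp} we now have $h\in G_p$. Write $h=E(\beta,y)h_0$, where $h_0$ acts on $\alpha$, $L_p$, $\beta$ by $s^{-1}$, $\mu$, $s$. Since $h_0C=C$, condition \eqref{curve} for $h$ gives $(y,L_p^*)\subseteq\Z_p$, that is, $y\in L_p$. All the factors of $g$ satisfy the conclusions of the theorem, and hence so does $g$.
\end{proof}

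\begin{lem}
Every element of $G_p$ is regular.
\end{lem}
\begin{proof}
Suppose that $p\mid s$, so that $nt^2=q(l)-rs\in p^2\Z_p$. Let $g\nu=(r',l',t',s')$. By \eqref{est} for $g^{-1}$ we know that $r'$, $l'$ and $n^2s'^m$ are integral. So $s'\in\Z_p$ if $n\geq5$, and $ps'\in\Z_p$ in any case. From $q(g\nu)=-n/4$ we get $4nt'^2\in p^{-1}\Z_p$, and hence $2ntt'\in p\Z_p$. Therefore $-1=(u,g\nu)\equiv-rs'\pmod p$. This forces $v_p(r)=1$ and $n\in\{3,4\}$.

If $n=3$ then $u\in3\Lambda_3$. Multiplying $g$ by some $E(\beta,y)$ we may assume that $u=r\alpha$. The element $g^{-1}E(\alpha,\delta)g=E(\beta,g^{-1}\delta/r)$ is regular, so it preserves $\Lambda_3$. But the coefficient of $\beta$ in the image of $\alpha$ is $-3/r^2\notin\Z_3$.

If $n=4$, let $gw=(r_w,l_w,t_w,s_w)$. The estimates above show that $l_w$ and $s_w$ are integral and that $r_w=-(w,g^{-1}\beta)$ is even. So $4t_w^2=q(l_w)-r_ws_w\in\Z_2$. The element $gE(\beta,w)g^{-1}=E(u,gw)$ sends $\beta$ to $\beta+r\,gw-r_wu$, so it is regular. By Lemma \ref{reg} we have $rl_w-r_wl\in4H_2$, whence $l_w\in2H_2$. It follows that $(gw,gw')$ is even for all $w$ and $w'$, which is absurd.
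\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We identify the cohomologies of $X$ and $Y$ with that of $K(A)$ by parallel transports inducing the markings. An equivalence $\Phi$ gives an isometry $g$ of $\Lambda_\Q$ which belongs to $G_p$ for every $p$. It is admissible by Theorem \ref{bound}. In the untwisted normalization $\Phi^H$ intertwines the operators equal to $i-j$ on $H^{i,j}$. These belong to $\mathfrak g_\C$, and their eigenspaces of eigenvalue $2$ in $\Lambda_\C$ are $\C\sigma_X$ and $\C\sigma_Y$. Twisting by $e^{\delta/2}$ we obtain $g\tilde\sigma_X\in\C\tilde\sigma_Y$.
\end{proof}

\section{Deformations of the duality}\label{defo}
In this section we deform the bundle $\cU$ of Theorem \ref{duality}. The method is Markman's \cite{M2}, and its application to derived equivalences comes from \cite{KK,MSYZ}. Kernels with $n_1=1$ are deformed in \cite{DWZ}. We have to keep track of the scalars as well.

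We let $\kappa_2$ be the component of degree four of $\ch\cdot e^{-c_1/\rk}/\rk$, a multiple of $c_2(\cEnd)$.
\begin{lem}\label{chern}
The slope of $\cU$ is $(-y/r-\delta/2,\ y'/r-\delta/2)$, and
$$
\kappa_2(\cU)=-\tfrac1{24}c_2(K(A))-\tfrac1{mr}\,\phi-\tfrac1{24}c_2(K(B)).
$$
\end{lem}
\begin{proof}
The restriction of $\cU$ to $\{x\}\times K(B)$, for $x$ general, is the image under $\iota$ of a semihomogeneous bundle of slope $y'_N/r$. By Lemma \ref{procesi} its Chern character is a multiple of $e^{y'/r-\delta/2}/\sqrt{\td}$. The same argument applies to the other factor, so only the component of $\kappa_2$ in $H^2\otimes H^2$ remains to be found. The second homology of a Kummer variety is spanned by cycles coming from the locus $N^\circ\subset N$ where $S_n$ acts freely, together with an exceptional line $C$, for which $\delta\cdot C=-1$.

On $N_A^\circ\times N_B^\circ$ the bundle $\cU$ becomes $\bigoplus_{\rho\in S_n}(1\times\rho)^*\cV$. So $\kappa_2$ is the projection of $\varpi_N^2/2$ to the $S_n\times S_n$-invariants. The only invariant in $Q_\C\otimes Q_\C$ is the scalar product, whose squared norm is $m$. The projection is therefore $\varpi^2/2m=-\phi|_H/mr$.

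The scheme $\eta^{-1}(C)$ is a disjoint union of double lines, indexed by an orbit $S_n/S_2$ in $N$. Each of them has class $\cO_C+\cO_C(1)\otimes\mathrm{sgn}$ in $S_2$-equivariant K-theory. So on $N_A^\circ\times C$ the Chern character of $\cU$ is an exterior product, and the mixed part of $\kappa_2$ vanishes. The same holds on $C\times N_B^\circ$.

On $C\times C$ the class of $\cU$ is a sum of bundles $\cO(i,j)$ with $i,j\in\{0,1\}$. Each of them contributes $(-1)^{i+j}/4$ to $\rk(\cU)\kappa_2$. The contributions of a free orbit in $S_n/S_2\times S_n/S_2$ cancel. There are $(n-2)!$ other orbits, and each contributes half the trace of a transposition on $\cV$. As $\rk\cU=n!\rk\cV$, the value of $\kappa_2$ is $1/2nmr$. This is also the value of $-\phi/mr$, since $\phi|_{\Q\delta}=-\delta\otimes\delta/2n$.
\end{proof}

\begin{lem}\label{stable}
There is a K\"ahler class $\omega$ on $K(A)$, orthogonal to no nonzero algebraic class, such that $\phi\omega$ is K\"ahler and $\cU$ is stable with respect to $\omega+\phi\omega$.
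\end{lem}
\begin{proof}
By the Fujiki relation the degree of a class $(c,c')$ is a positive multiple of $(c,\omega)+(c',\phi\omega)$, an expression which is linear in $\omega$. We first evaluate it at an ample class $l$ of $A$. The class $\phi l$ is ample on $B$ because $\phi$ preserves the orientation. A subsheaf of $\cU$ gives an $S_n\times S_n$-invariant subsheaf of $\bigoplus_\rho(1\times\rho)^*\cV$ on $N_A\times N_B$, with proportional degree. The summands are stable, have the same degree and distinct first Chern classes, and are permuted transitively. So for a nonzero subsheaf of smaller rank the ratio of degree to rank is less than for $\cU$. By integrality the difference is bounded away from zero.

Let $\omega_1$ be a very general class close to $l-\epsilon\delta$, with $\epsilon>0$ small. Then $\omega_1$ and $\phi\omega_1$ are K\"ahler, so the $\omega_1$-degrees of the subsheaves of $\cU$ are bounded above. We can take $\omega=l+\epsilon'\omega_1$ with $\epsilon'>0$ small and very general.
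\end{proof}

For $Z$ of Kummer type, the automorphisms acting trivially on $H^2$ form a group $(\Z/n)^4\rtimes\{\pm1\}$ \cite{BNS,HT}. We let $\Gamma$ be the $n_1$-torsion of its unique abelian subgroup of index two. For $Z=K(B)$ this is $B[n_1]$. Every class in $n_1L+\Z\delta$ is the class of a $\Gamma$-equivariant smooth line bundle. Indeed $\cO(\delta)$ is linearized on $K(B)$, and in general the obstruction lies in $H^3(\Gamma,\Z)$, which is killed by $n_1$.

\begin{defn}
A \emph{twisted bundle} on $X\times Z$ is a $\Gamma$-equivariant smooth vector bundle with an invariant Dolbeault operator whose square is a scalar form in $\C\bar\sigma_X+\C\bar\sigma_Z$.
\end{defn}
This form represents the $(0,2)$-part of the slope, up to the factor $-2\pi i$. Every equivariant smooth line bundle can be made into a twisted bundle. For a twisted bundle $\cU$ with restrictions $\cU_x$ to $\{x\}\times Z$, the bundles $\cEnd\,\cU$ and $\cHom(\cU_x,\cU_{x'})$ are holomorphic.

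\begin{prop}\label{deform}
Let $\gamma$ be of type $(n_1,n_2)$. Given one of two marked manifolds $X$ and $Z$, we can choose the other so that $\sigma_Z=\phi\sigma_X$ and the following holds. There is a twisted bundle $\cU$ on $X\times Z$, of slope $(-y/r-\delta/2,\ y'/r-\delta/2)$, such that
\begin{equation}\label{BO}
H^*(Z,\cHom(\cU_x,\cU_{x'}))^\Gamma=0\ \textrm{ if }x\neq x',\qquad H^0(Z,\cEnd\,\cU_x)^\Gamma=\C.
\end{equation}
\end{prop}
\begin{proof}
Replacing $\gamma$ by $E(\beta,n_1l')\gamma E(\beta,l)$, with $l,l'\in H$, changes neither its type nor $\phi$. The slope changes by the class of an equivariant line bundle. So we may assume that $q(y)>0>q(y')$. Then $y$ and $\phi^{-1}y'$ span a plane of signature $(1,1)$. Let $A$ be a torus whose period is orthogonal to this plane, and let $B$ have as period its image under $\phi$. These tori are projective and $\gamma$ is a Hodge isometry by \eqref{phi}. Theorem \ref{duality} proves the statement for the pair $K(A),K(B)$.

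Let $\omega$ be as in Lemma \ref{stable}. We normalize $\sigma_Z=\phi\sigma_X$ and give the product the hyperk\"ahler metric of class $\omega+\phi\omega$, which is preserved by $\Gamma$. Then $\phi$ commutes with the action of $SU(2)$ on $H^2$, so $c_2(\cEnd\,\cU)$ is $SU(2)$-invariant by Lemma \ref{chern}. We use two theorems of Verbitsky \cite{V1}.
\begin{itemize}
\item If a polystable bundle has $SU(2)$-invariant classes $c_1$ and $c_2$, its Hermite--Einstein connection is hyperholomorphic, that is, integrable for all the induced complex structures.
\item The dimensions of the cohomology groups of a hyperholomorphic bundle are the same for all these complex structures.
\end{itemize}
The bundle $\cEnd\,\cU$ is polystable. Its Hermite--Einstein connection is unique and hence $\Gamma$-invariant. The multiplication is a holomorphic section of a Hermite--Einstein bundle of degree zero, so it is parallel. Thus the connection comes from an invariant unitary connection on $\cU$, and we may assume that the trace of its curvature is harmonic.

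This makes $\cU$ a twisted bundle at every point of the twistor line. At the initial point we recover the given structure up to isomorphism, because $H^1(\cO)=0$. The scalar parts of the curvature cancel in $\cHom(\cU_x,\cU_{x'})$, which is therefore hyperholomorphic. The dimensions of the $\Gamma$-isotypic parts of its cohomology groups are upper semicontinuous with constant sum, so they are constant. Hence \eqref{BO} holds along the line.

By the choice of $\omega$ the line contains a point where the Picard group of $X$, and so that of $Z$, is trivial. At such a point the K\"ahler cones are the positive cones \cite{Hu}. All the sheaves on $X\times Z$ have $c_1=0$, so $\cEnd\,\cU$ is polystable for every K\"ahler class. We can therefore repeat the argument with any twistor line through $X$, or through $Z$. Any two points of $\mathfrak M$ are joined by a chain of twistor lines meeting at points with trivial Picard group \cite{V2} (see also \cite{M2}), and this completes the proof.
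\end{proof}

\section{Common duals}\label{suf}
Let $X$, $Y$ and $g$ be as in Theorem \ref{main}(2). We look for an isotropic vector that will be the class of a point on an orbifold dual to both $X$ and $Y$.

\begin{defn}
Let $p\mid 2n$. A plane in $\Lambda\otimes\Q_p$, meeting $\Lambda_p$ in the lattice $S$, is \emph{good} if the map $S/pS\to\Lambda_p/(p\Lambda_p+\Z_p\delta)$ is injective. A primitive isotropic vector $z\in\Lambda$ is \emph{$(n_1,n_2)$-adapted} if
\begin{itemize}
\item $(z,\beta)$ is nonzero and prime to $n_1$;
\item $z\in\Z\beta+\Z\delta+n_2\Lambda$;
\item the plane $\langle\beta,z\rangle$ is good for every $p\mid2n$.
\end{itemize}
\end{defn}
Goodness is an open condition, invariant under $O(\Lambda)$, and it holds if $S$ is unimodular.

\begin{lem}\label{normal}
If $z$ is $(n_1,n_2)$-adapted and $(z,\beta)<0$, then $\gamma\pi z=\beta$ for some $\pi\in W^+_\beta$ and some $\gamma$ of type $(n_1,n_2)$.
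\end{lem}
\begin{proof}
Write $z=r\alpha+x+s\beta$ and $x/r=(l+t\delta)/d$, where $d$ is the order of $x/r$ in $L_\Q/L$. The transvections $E(\beta,y)$ change $l+t\delta$ by arbitrary elements of $dL$, so we may assume $t\neq0$. No prime dividing both $2nt$ and $d$ divides $l$, by goodness and by the minimality of $d$. By the Chinese remainder theorem we may then assume that no prime divisor of $2nt$ divides $l$. This means that $(l+t\delta,L)=\Z$.

By Eichler's criterion \cite{GHS}, two vectors with this property and with the same square are related by a product of transvections. So we find $\pi\in W_\beta^+$ with $\pi z\in\Lambda_0$, and then $\gamma\in SO^+(\Lambda_0)$ with $\gamma\pi z=\beta$. Modulo $n_2$ the vector $\pi z$ is a multiple of $\beta$, and hence so is $\gamma\beta=(r,y',0,*)$. Since $r$ is prime to $n_1$, we can compose $\gamma$ with some $E(\beta,l')$ so that $y'\in n_1H$. Then $\gamma\beta\equiv r\alpha\pmod{n_1}$, because $\gamma\beta$ is isotropic.
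\end{proof}

\begin{lem}\label{cusp}
There are a coprime factorization $n=n_1n_2$ and a vector $z\perp\tilde\sigma_X$ such that $z$ and $gz$ are $(n_1,n_2)$-adapted.
\end{lem}
\begin{proof}
Let $P\eqdef\Lambda\cap\tilde\sigma_X^\perp$. It is a primitive nondegenerate sublattice of rank at least three. It contains $\beta$, $u\eqdef g^{-1}\beta$, $2\nu$, and $\tilde h\eqdef E(\beta,\delta/2)h$ for every algebraic class $h\in L$. The vector $\alpha_0\eqdef\nu-\frac n4\beta$ is isotropic and orthogonal to $\tilde h$, and $(\alpha_0,\beta)=-1$.

Since $g$ is admissible, the first two conditions for $gz$ follow from those for $z$, provided that $(z,u)\neq0$. The third one says that $\langle u,z\rangle$ is good. The isotropic lines of $P_\Q$ form a smooth quadric with a rational point, so weak approximation holds. It is therefore enough to find, for each $p\mid2n$, an isotropic $z\in P_p$ satisfying the congruence conditions at $p$ and such that $\langle\beta,z\rangle$ and $\langle u,z\rangle$ are good.

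We put all odd prime factors of $n$ in $n_1$, and for them we take $z=\alpha_0$. Now let $p=2$.

Suppose first that $(P,\beta)=\Z$, and let $n_2=1$. There is an isotropic $a\in P$ with $(a,\beta)=-1$. If $n$ is even we take $z=a$. If $n$ is odd, let $d$ be the projection of $2\nu$ to $\langle a,\beta\rangle^\perp$. Then $d\equiv\delta\pmod{2\Lambda}$, and $a'=a+d+q(d)\beta$ is isotropic and not congruent to $a$. We take $z\in\{a,a'\}$ not congruent to $u$ modulo $2\Lambda$. As $q(\delta)$ is odd, $z$ is not congruent to $u+\delta$ either, and so $\langle u,z\rangle$ is good.

Suppose now that $(P,\beta)=2\Z$, and let $n_2$ be the largest power of $2$ dividing $n$. Let $h$ be a primitive algebraic class. We have $h\not\equiv\delta\pmod{2L}$, since otherwise $\nu+h/2$ would belong to $P$. So $\langle\beta,h\rangle$ is good. If $u=\pm\beta$, or if $\langle\beta,u\rangle$ is good, we take
$$z=\beta+\epsilon\tilde h+\epsilon^2q(h)\alpha_0$$
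with $\epsilon\neq0$ sufficiently small in $\Z_2$.

In the remaining case the lattice $S$ of $\langle\beta,u\rangle$ has a basis $\beta,d$ with $d\equiv\delta\pmod{2\Lambda_2}$. Then $q(d)\equiv-n\pmod 4$. Moreover $d\in2\nu+2P_2$, so $(d,\beta)\equiv2\pmod4$. Write $u=s\beta+kd$ with $k\neq0$. Here $s$ is odd, because $(u,\Lambda)=\Z$. Since $u$ is isotropic we have
$$
k\,q(d)=-s(d,\beta)\equiv2\pmod4 .
$$
This is impossible if $4\mid n$. If $n\equiv2\pmod4$ it gives $u\equiv\beta+\delta$ modulo $2$, which we have excluded. So $n$ is odd and $k$ is even. We choose $e\in P_2$ outside $S+2P_2$, and adding $d$ if necessary we assume that $(e,\beta)\equiv2\pmod4$. The vector $z=2e+s'\beta$, with $s'=-2q(e)/(e,\beta)\in\Z_2$, is isotropic. The two planes are $\langle\beta,e\rangle$ and $\langle u,se-s'\frac k2d\rangle$, and both are good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
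Let $\epsilon$ be the isometry fixing $\alpha$ and $\beta$ and equal to $-1$ on $L$. Then $E(\beta,\delta)\epsilon$ is admissible, fixes $\beta$ and $\C\tilde\sigma_X$, and reverses the orientation. So we may assume that $g\in W^+$.

Let $z$ be as in Lemma \ref{cusp}. Changing the signs of $z$ and $g$ we may assume that $(z,\beta)$ and $(gz,\beta)$ are negative. Lemma \ref{normal} gives $\gamma_1\pi_1z=\beta=\gamma_2\pi_2gz$, and we denote by $r_i,y_i,y_i',\phi_i$ the data attached to $\gamma_i$. The isometry $\gamma_2\pi_2g\pi_1^{-1}\gamma_1^{-1}$ belongs to $W_\beta^+$, so it has the form $E(\beta,x)\mu$. As $g$ is admissible, this isometry preserves $\Z\alpha+\Z\delta+n_1\Lambda$. Applying it to $\alpha$ we see that
\begin{equation}\label{level}
x\in n_1L+\Z\delta .
\end{equation}

We change the markings of $X$ and $Y$ by the monodromy parts of $\pi_1$ and $\pi_2$. By \eqref{remark} the images of the old extended periods under $\pi_1$ and $\pi_2$ are $E(\beta,b_1)\sigma_X$ and $E(\beta,b_2)\sigma_Y$, with $b_i\in\delta/2+L$. They are orthogonal to $\gamma_1^{-1}\beta$ and $\gamma_2^{-1}\beta$, so $b_i-y_i/r_i$ is of type $(1,1)$. By \eqref{phi}, after rescaling $\sigma_Y$, we obtain
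\begin{equation}\label{match}
E(\beta,x+\mu y_1'/r_1)\,\mu\phi_1\sigma_X=E(\beta,y_2'/r_2)\,\phi_2\sigma_Y .
\end{equation}

Proposition \ref{deform}, applied to $\gamma_1$ and $X$, gives a manifold $Z$ and a twisted bundle $\cU_1$ on $X\times Z$. We change the marking of $Z$ by $\mu$ and apply the proposition to $\gamma_2$ and $Z$. This gives a manifold $Y'$ and a twisted bundle $\cU_2$ on $Y'\times Z$. By \eqref{match} the marked manifolds $Y$ and $Y'$ have the same period, so they are bimeromorphic by the global Torelli theorem \cite{V3}. Both $Z$ and $Y'$ carry a rational $(1,1)$-class of positive square, so they are projective \cite{Hu}.

We now compare slopes modulo classes of type $(1,1)$. Those of $\cU_1$ along $X$ and of $\cU_2$ along $Y'$ are $-b_i-\delta/2\in L$. By \eqref{match} their slopes along $Z$ differ by $x+(\mu\delta-\delta)/2$, which belongs to $n_1L+\Z\delta$ by \eqref{level}. So, after tensoring by equivariant line bundles, the squares of the two Dolbeault operators are the same multiple of $\bar\sigma_Z$. This operation does not affect \eqref{BO}.

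Let $\mathcal T$ be the restriction of $\cU_1$ to one fiber $\{x_0\}\times Z$, and let $\mathcal B\eqdef\cEnd\,\mathcal T$. Then $\mathcal B$ is a $\Gamma$-equivariant Azumaya algebra on $Z$, and the $\cHom(\mathcal T,\cU_i)$ are equivariant holomorphic bundles of $\mathcal B$-modules. All of them are algebraic by GAGA. They define integral functors
$$
\D(X)\longrightarrow\D_\Gamma(Z,\mathcal B)\longleftarrow\D(Y').
$$
The groups in \eqref{BO} are the Ext groups between the images of points, and they are concentrated in degrees $0,\ldots,2m$. These are the hypotheses of the Bondal--Orlov criterion (see \cite{Br}, and \cite{LP} for a general target), so both functors are fully faithful.

The group $\Gamma$ acts faithfully on the connected variety $Z$ and preserves its symplectic form. Hence $\D_\Gamma(Z,\mathcal B)$ is indecomposable with Serre functor $[2m]$, as in \cite[\S4]{BKR}. A nonzero admissible subcategory of such a category is the whole of it, so both functors are equivalences and $\D(X)\cong\D(Y')$.

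Finally, birational projective varieties of Kummer type are derived equivalent by \cite[Theorem 6.5]{DWZ}, which we use only here. So $\D(Y')\cong\D(Y)$.
\end{proof}

\begin{remark}
Taking $Y=X$ and $g=1$ we see that, for $n$ odd, every projective variety of Kummer type is derived equivalent to a twisted quotient of another one by the full group of scalars $(\Z/n)^4$. For $n\equiv2\pmod4$ the additional assumption on $g$ is needed only when $(P,\beta)=2\Z$. We do not know whether it can be removed in that case.
\end{remark}

\end{document}
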